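\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm,nohead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainlemma}[lemma]{Main Lemma}
\newtheorem*{teoa}{Theorem A}
\newtheorem*{teob}{Theorem B}
\newtheorem*{teoc}{Theorem C}
\newtheorem*{teod}{Theorem D}
\newtheorem*{teoe}{Theorem E}
\newtheorem*{corf}{Corollary F}

\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hgt}{\operatorname{ht}}

\title{On maximal displacements of torus maps and sublinear diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
D\'avalos proved that the orbits of a torus homeomorphism homotopic to the identity deviate by a bounded amount from any rational segment in the boundary of its rotation set. We give a short proof of this theorem from the Jordan curve theorem and an average over two invariant measures, with no Brouwer theory and no periodic orbits. The bound is an explicit function of the maximal displacement and of the length of the segment. The proof only requires the slope of the segment to be rational. Together with a theorem of Passeggi and Sambarino, this gives the rational slope case of the Franks--Misiurewicz conjecture.
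\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, and let $F:\R^2\to\R^2$ be a lift of $f$. The \emph{rotation set} $\rho(F)$ consists of all the limits
$$\lim_{i\to\infty}\frac{F^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\R^2,\quad n_i\to\infty .$$
Misiurewicz and Ziemian \cite{mz} showed that it is compact and convex, so it is a point, a segment or a set with interior. By its definition, $\rho(F)$ locates the displacement $F^n(z)-z$ only up to an error $o(n)$. When this error is unbounded one speaks of \emph{sublinear diffusion}. It does occur when $\rho(F)$ is a point, even for smooth area preserving maps \cite{kt}.

In \cite{dav}, D\'avalos showed that a rational segment in the boundary of $\rho(F)$ prevents sublinear diffusion across that segment. Theorems A to D below are his. For the first one, recall that $f$ is \emph{annular} if there are a lift $G$ of some iterate $f^k$, $k\geq1$, and a nonzero $v\in\Z^2$ such that $\langle G^n(z)-z,v\rangle$ is bounded over $z\in\R^2$ and $n\in\Z$.

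\begin{teoa}
Suppose that $\rho(F)$ is a non-degenerate segment of rational slope which meets $\Q^2$. Then $f$ is annular.
\end{teoa}

The second one is a one-sided version, which also applies to rotation sets with interior.

\begin{teob}
Let $v\in\Q^2$ be nonzero. Suppose that $\langle p,v\rangle\leq0$ for all $p\in\rho(F)$, with equality for at least two points $p$. Then $\langle F^n(z)-z,v\rangle$ is bounded above over $z\in\R^2$ and $n\in\N$.
\end{teob}

For rational polygons this controls every direction.

\begin{teoc}
Suppose that $\rho(F)$ is a non-degenerate polygon with vertices in $\Q^2$. Then the distance from $F^n(z)-z$ to $n\rho(F)$ is bounded over $z\in\R^2$ and $n\in\N$.
\end{teoc}

In \cite{dav} these three statements are derived from a main theorem, a dichotomy between bounded horizontal displacement and positive horizontal speed, with an explicitly constructed threshold. Our threshold is given by a formula. Fix $D\geq1$ such that both coordinates of $F(z)-z$ lie in $[-D,D]$ for all $z$. Given $a<b$, put
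\begin{equation}\label{eq.M}
\omega=\min\{1,\,b-a\},\qquad M=10^6\,(D/\omega)^2 .
\end{equation}

\begin{teod}
Let $(0,a)$ and $(0,b)$ belong to $\rho(F)$, with $a<b$. Then either
\begin{itemize}
\item $\sup_{z\in\R^2,\,n\in\N}\ \pr_1(F^n(z)-z)<M$, or
\item there are $z\in\R^2$ and $N\in\N$ with $\pr_1(F^{nN}(z)-z)>n$ for all $n\in\N$.
\end{itemize}
\end{teod}

The statement in \cite{dav} assumes $a<0<b$. Its threshold is built from an auxiliary foliation, and we do not compare it numerically with (\ref{eq.M}).

The proof in \cite{dav} uses Le Calvez's equivariant version of the Brouwer translation theorem \cite{lc05}, Jaulent's maximal isotopies, Atkinson's lemma, realization theorems of Franks and Handel, and the results of \cite{dav0}. It then treats separately the possible shapes of the leaves of a transverse foliation. Le Calvez and Tal \cite{lct} developed its ideas into a forcing theory, with which they excluded sublinear diffusion for every rotation set with interior. The same theory has been applied to segments of irrational slope \cite{st} and to analogs of Theorem A in higher genus \cite{gt}. All these arguments rest on transverse foliations. Other proofs of bounded deviations need an extra hypothesis: preservation of area in \cite{gkt}, $C^{1+\epsilon}$ regularity and a rotation set with interior in \cite{az}, and minimality in \cite{koc}.

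The purpose of this article is to prove Theorem D directly. The only plane topology we use is the Jordan curve theorem. Since no periodic orbit is involved, the supporting line does not have to contain rational points, and we obtain the following stronger statement.

\begin{teoe}
Let $\alpha=\max\pr_1(\rho(F))$, and suppose that $(\alpha,a)$ and $(\alpha,b)$ belong to $\rho(F)$, with $a<b$. Then
$$\sup_{z\in\R^2,\ n\in\N}\ \big(\pr_1(F^n(z)-z)-n\alpha\big)<M .$$
\end{teoe}

For irrational $\alpha$, Theorem E seems to be new in this generality. Franks and Misiurewicz \cite{fm} conjectured that a segment of rational slope without rational points is never a rotation set. Passeggi and Sambarino \cite{ps}, building on \cite{kps}, proved that a counterexample must have unbounded deviations. Their theorem and Theorem E together give the following.

\begin{corf}
If $\rho(F)$ is a non-degenerate segment of rational slope, then it contains a point of $\Q^2$.
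\end{corf}

Two ingredients of our proof have precedents. Playing two vertical speeds against a long horizontal excursion is the principle behind \cite{dav}. Cutting the plane along straight half-lines that land on an invariant or extremal set is a classical device in the study of Birkhoff attractors \cite{lc88}, and half-lines issued from the extreme points of a continuum are also used in \cite[\S2]{ps}. The step for which we know no precedent is to follow one maximal displacement both forwards and backwards in time, which yields the inequality of Main Lemma \ref{main}.

Section \ref{sec.prel} collects notation and elementary facts, including the one topological lemma we need. Section \ref{sec.abc} derives Theorems A, B, C and Corollary F from Theorem E. Theorems D and E are proved in Section \ref{sec.proof}.

\section{Preliminaries}\label{sec.prel}

\subsection{Notations.}

We write $\N=\{1,2,\dots\}$. The coordinates $\pr_1(z)$ and $\pr_2(z)$ of a point are abbreviated to $x(z)$ and $y(z)$, so that $\{x\leq0\}$ is the closed left half-plane. The \textbf{height} $\hgt(X)$ of a set $X\subset\R^2$ is the diameter of $y(X)$, with $\hgt(\emptyset)=0$. We write $\one[\,\cdot\,]$ for the indicator of a condition. The orbit of a point $w\in\R^2$ is denoted $w_t=F^t(w)$, and its vertical steps are
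$$\Delta_t(w)=y(w_{t+1})-y(w_t).$$
The functions $\Delta_t$ are $\Z^2$-periodic and bounded by $D$ in absolute value.

\subsection{The rotation set.}\label{sec.rot}

We regard a Borel probability measure on $\T^2$ as a measure on $[0,1)^2$. If $\mu$ is $f$-invariant, its \emph{rotation vector} is
$$\int (w_{t+1}-w_t)\,d\mu(w),$$
which does not depend on $t$. Every point of $\rho(F)$ is the rotation vector of an invariant probability measure: take a weak limit of the uniform measures on the orbit segments which define that point. It is also immediate from the definition that $\rho(AFA^{-1})=A\rho(F)$ for $A\in\mathrm{SL}(2,\Z)$.

\subsection{The maximal deviation.}\label{sec.e}

Let $\alpha$ be the first coordinate of the rotation vector of an invariant probability measure $\mu$. For $n\geq0$ define
$$d(n)=\max_{w\in\R^2}\big(x(w_n)-x(w)\big),\qquad e(n)=d(n)-n\alpha,$$
and for $n\geq1$ let
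$$\bar e(n)=\frac1n\sum_{t=0}^{n-1}e(t).$$
The $\mu$-average of $x(w_n)-x(w)$ is $n\alpha$, so $e(n)\geq0=e(0)$. Directly from the definitions,
\begin{equation}\label{eq.e}
e(m+n)\leq e(m)+e(n),\qquad |e(m)-e(n)|\leq 2D\,|m-n| .
\end{equation}
If $\alpha=\max\pr_1(\rho(F))$, then $\limsup d(n)/n\leq\alpha$ by the definition of $\rho(F)$. In that case $e(n)=o(n)$, and hence $\bar e(n)=o(n)$.

\subsection{A consequence of the Jordan curve theorem.}\label{sec.jordan}

Let $h$ be a homeomorphism of $\R^2$ which commutes with the integer translations, and let $C=h(\{x\leq0\})$. The function $x$ attains a maximum $r$ on $C$, and $\operatorname{int}C\subset\{x<r\}$. Choose a rightmost point $\zeta$ of $C$. It lies on $\partial C$, so $\zeta=h(0,s)$ for some $s$. We call
$$\kappa=s-y(\zeta)$$
the \textbf{offset} of $C$ at $\zeta$.

\begin{lemma}\label{jordan}
Let $\gamma$ be a path which starts at $h(0,s')$ and avoids $\operatorname{int}C$.
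\begin{enumerate}
\item If $\gamma$ ends at $h(0,s'')$, then $|s'-s''|\leq 2+\hgt(\gamma\cap\{x\geq r\})$.
\item If $\gamma\cap\{x\geq r\}$ is a nonempty subset of the horizontal line $\{y=y_0\}$, then $|s'-y_0-\kappa|\leq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\in\Z$, let $\lambda_j$ be the horizontal half-line going rightwards from $\zeta+(0,j)=h(0,s+j)$. It meets $C$ only at its initial point. Hence $h^{-1}(\lambda_j)$ and $(-\infty,0]\times\{s+j\}$ together form a properly embedded line. By the Jordan curve theorem, this line separates the quadrant $\{x\leq0,\ y>s+j\}$ from the quadrant $\{x\leq0,\ y<s+j\}$.

In item 1, the path $h^{-1}(\gamma)$ joins $(0,s')$ to $(0,s'')$ inside $\{x\geq0\}$. Therefore $\gamma$ meets $\lambda_j$ whenever $s+j$ lies strictly between $s'$ and $s''$. There are at least $|s'-s''|-1$ such integers $j$. The $\lambda_j$ lie in $\{x\geq r\}$ and are spaced one unit apart, so $\hgt(\gamma\cap\{x\geq r\})\geq|s'-s''|-2$.

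For item 2, choose $j$ with $|y_0-y(\zeta)-j|\leq1/2$. Follow $\gamma$ up to a point of $\{x\geq r\}$, then move vertically to $\lambda_j$, and then along $\lambda_j$ to $h(0,s+j)$. Item 1 applied to this path gives $|s'-s-j|\leq5/2$. Adding the two inequalities proves the claim.
\end{proof}

\section{Theorems A, B and C.}\label{sec.abc}

Let $v\in\Q^2$ be nonzero, and suppose that $\langle\,\cdot\,,v\rangle$ attains its maximum $\alpha_v$ on $\rho(F)$ at more than one point. We claim that there is $M_v$ such that
\begin{equation}\label{eq.v}
\langle F^n(z)-z,v\rangle\leq n\alpha_v+M_v\qquad\text{for all }z\in\R^2,\ n\in\N.
\end{equation}
After scaling, $v$ is a primitive integer vector, and so it is the first row of some $A\in\mathrm{SL}(2,\Z)$. Since $\pr_1(Az)=\langle z,v\rangle$, the claim is Theorem E for $AFA^{-1}$.

\medskip
\noindent\textbf{Theorem B.} This is (\ref{eq.v}) with $\alpha_v=0$.

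\medskip
\noindent\textbf{Theorem A.} Let $v\in\Z^2$ be a nonzero vector normal to the segment. Take $p\in\rho(F)$ and $k\in\N$ with $kp\in\Z^2$, and put $G=F^k-kp$. By (\ref{eq.v}) for $v$ and for $-v$, the quantity $\langle G^n(z)-z,v\rangle$ is bounded for $n\geq0$. Replacing $z$ by $G^{-n}(z)$ gives the same bound for negative times.

\medskip
\noindent\textbf{Theorem C.} Let $v_1,\dots,v_k\in\Z^2$ be outward normals to the sides, and let $p$ be an interior point of $\rho(F)$. Choose $s>0$ so that $s(\alpha_{v_i}-\langle p,v_i\rangle)\geq M_{v_i}$ for every $i$. By (\ref{eq.v}), the vector $\xi=F^n(z)-z$ satisfies $\langle\xi+sp,v_i\rangle\leq(n+s)\alpha_{v_i}$ for every $i$. Thus $\xi+sp=(n+s)q$ for some $q\in\rho(F)$, and
$$|\xi-nq|=s\,|q-p|\leq s\operatorname{diam}\rho(F).$$

\medskip
\noindent\textbf{Corollary F.} After a conjugation in $\mathrm{SL}(2,\Z)$ we have $\rho(F)=\{\alpha\}\times[a,b]$ with $a<b$, and we must show that $\alpha\in\Q$. Theorem 1.1 of \cite{ps} states that if $\rho(F)$ has this form and $\alpha\notin\Q$, then $|\pr_1(F^n(z)-z)-n\alpha|$ is unbounded over $z$ and $n$. This quantity is bounded, by (\ref{eq.v}) for $v=(\pm1,0)$.

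\section{Proof of Theorem D.}\label{sec.proof}

\subsection{Idea of the proof.}

Iterate the half-plane $\{x\leq0\}$ forwards. Its image at time $t$ touches a vertical line $\{x=r_t\}$ at a periodic row of rightmost points, and these points cut the region between the image and the line into a row of pockets. Lemma \ref{jordan} shows that an orbit lying deep in a pocket moves by a bounded number of pockets at each step, where the bound does not depend on $D$.

Now fix $n$ and iterate $\{x\geq r_n\}$ backwards from time $n$. This gives a second row of pockets, bounded on the left by a line $\{x=l_t\}$. The first row at time $n$ and the second row at time $0$ correspond to each other under $F^n$. Comparing the two ways of numbering the pockets prescribes, up to an error, the vertical motion of every orbit while it is in the strip $\{l_t\leq x\leq r_t\}$.

As there are two different vertical speeds, the strip has to be narrow on average. Its width is about $e(t)+e(n-t)-e(n)$, so $e$ is nearly additive. Being also sublinear, $e$ has to be bounded.

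\subsection{Statement of the main lemma and proof of Theorems D and E.}

\begin{mainlemma}\label{main}
Let $\mu$ and $\nu$ be $f$-invariant probability measures with rotation vectors $(\alpha,a)$ and $(\alpha,b)$, where $a<b$. Then, for every $n\in\N$,
$$(b-a)\big(2\bar e(n)-e(n)\big)\leq 8\,\bar e(n)+700\,D^2 .$$
\end{mainlemma}

This lemma is proved in $\S\S$\ref{sec.forward}--\ref{sec.average}. We first deduce the theorems from it.

\begin{proof}[Proof of Theorem E]
By $\S$\ref{sec.rot} there are invariant measures with rotation vectors $(\alpha,a)$ and $(\alpha,b)$. Replacing the second one by a convex combination of the two, we may assume that $b-a=\omega\leq1$.

Let $n,T\in\N$ and $m=\lceil n/T\rceil$. We apply the Main Lemma to $F^T$ at time $m$. This replaces $D$ by $TD$, $\omega$ by $T\omega$, and $e(j)$ by $e(jT)$. By (\ref{eq.e}), $e(mT)$ is within $2DT$ of $e(n)$. Also, the average
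$$\frac1m\sum_{j=0}^{m-1}e(jT)=\int_0^1e(T\lfloor ms\rfloor)\,ds$$
is within $2DT$ of $\bar e(n)=\int_0^1e(\lfloor ns\rfloor)\,ds$, because the two arguments of $e$ differ by at most $T$. Hence
$$2\bar e(n)-e(n)\ \leq\ 6DT+\frac{8(\bar e(n)+2DT)+700\,D^2T^2}{T\omega}\ \leq\ \frac1\omega\Big(\frac{8\bar e(n)}{T}+722\,D^2T\Big).$$
Put $K=200D/\omega$, and suppose that $\bar e(n)\geq4K^2$. Then there is an integer $T$ between $\sqrt{\bar e(n)}/(10D)$ and $\sqrt{\bar e(n)}/(8D)$. For this $T$, the right-hand side is at most $K\sqrt{\bar e(n)}$. Since $(n+1)\bar e(n+1)=n\bar e(n)+e(n)$, we have shown that
\begin{equation}\label{eq.growth}
\bar e(n)\geq4K^2\quad\Longrightarrow\quad (n+1)\,\bar e(n+1)\geq(n+2)\,\bar e(n)-K\sqrt{\bar e(n)} .
\end{equation}

Suppose that $\bar e(n_0)\geq4K^2$ for some $n_0$. By induction, (\ref{eq.growth}) gives $\bar e(n+1)\geq\big(1+\frac1{2n+2}\big)\bar e(n)$ for all $n\geq n_0$. It follows that $\bar e(n)/\sqrt{n+1}$ is nondecreasing for $n\geq n_0$. We now rewrite (\ref{eq.growth}) as
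$$\frac{\bar e(n+1)}{n+2}\geq(1-\epsilon_n)\,\frac{\bar e(n)}{n+1},\qquad\text{where}\quad \epsilon_n=\frac{K}{(n+2)\sqrt{\bar e(n)}} .$$
Here $\epsilon_n\leq1/2$ and $\epsilon_n=O(n^{-5/4})$, so $\prod_{n\geq n_0}(1-\epsilon_n)>0$. This contradicts $\bar e(n)=o(n)$.

Thus $\bar e(n)<4K^2$ for every $n$. Averaging the inequality $e(n)\leq e(t)+e(n-t)$ over $t=0,\dots,n$, we get
$$e(n)\leq2\bar e(n+1)<8K^2=0.32\,M. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $\alpha=\max\pr_1(\rho(F))$, so that $\alpha\geq0$. If $\alpha=0$, Theorem E gives the first alternative. If $\alpha>0$, apply Birkhoff's theorem to an invariant measure whose rotation vector has first coordinate $\alpha$. It gives $z\in\R^2$ and $c>0$ such that $\pr_1(F^m(z)-z)>cm$ for all large $m$. The second alternative then holds for every sufficiently large $N$.
\end{proof}

\subsection{Following an orbit forwards.}\label{sec.forward}

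From now on $n\in\N$ is fixed. For $0\leq t\leq n$ let
$$C_t=F^t(\{x\leq0\}),\qquad r_t=\max_{C_t}x,$$
and let $\kappa_t$ be the offset of $C_t$ at some rightmost point (see $\S$\ref{sec.jordan}). We have $r_0=\kappa_0=0$, and
\begin{equation}\label{eq.r}
|r_{t+1}-r_t|\leq D,\qquad d(t)-1\leq r_t\leq d(t).
\end{equation}
For the lower bound on $r_t$, move a point realizing $d(t)$ into $\{-1<x\leq0\}$ by an integer translation.

Given $w\in\R^2$, move horizontally to the left from $w_t$ until $C_t$ is first reached. Call the segment so described $\sigma_t$, call its left end $q$, and define
$$P_t(w)=y(F^{-t}(q)).$$
If $x(w)\leq0$, then $q=w_t$ and $P_t(w)=y(w)$. If $x(w)\geq0$, then $\sigma_t$ avoids $\operatorname{int}C_t$ and $q=F^t(0,P_t(w))$. In either case $P_0(w)=y(w)$.

The next lemma says that, up to a controlled error, $P_t(w)$ changes only while the orbit is to the right of $r_t$. Put
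\begin{align*}
\chi_t(w)&=\one[\,x(w_t)>r_t\,],\\
\theta_t(w)&=2\cdot\one[\,x(w)>0,\ x(w_t)\leq r_t\,]+20D\cdot\one[\,|x(w_t)-r_t|\leq2D\,].
\end{align*}

\begin{lemma}\label{forward}
There are numbers $c_0,\dots,c_{n-1}\in[-11D,11D]$ such that, for every $w\in\R^2$,
$$\Big|\,P_n(w)-y(w)-\sum_{t=0}^{n-1}\chi_t(w)\big(\Delta_t(w)+c_t\big)\Big|\ \leq\ 3+\sum_{t=0}^{n-1}\theta_t(w).$$
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq.step}
|P_{t+1}(w)-P_t(w)|\leq
\begin{cases}
2D+2&\text{for every }w,\\
2&\text{if }x(w_t)<r_t-2D.
\end{cases}
\end{equation}
The difference vanishes if $x(w)\leq0$. Otherwise $F(\sigma_t)\cup\sigma_{t+1}$ is a path from $F^{t+1}(0,P_t(w))$ to $F^{t+1}(0,P_{t+1}(w))$ which avoids $\operatorname{int}C_{t+1}$. Its height is at most $2D$, and it lies in $\{x\leq x(w_t)+D\}$. If $x(w_t)<r_t-2D$, it therefore misses $\{x\geq r_{t+1}\}$. So (\ref{eq.step}) follows from item 1 of Lemma \ref{jordan}.

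Now let $c_t=\kappa_{t+1}-\kappa_t$, and set
$$Q_t=\begin{cases}P_t(w)&\text{if }x(w_t)\leq r_t,\\ y(w_t)+\kappa_t&\text{if }x(w_t)>r_t.\end{cases}$$
Then $Q_0=y(w)$. Item 2 of Lemma \ref{jordan}, applied to $\sigma_t$, gives $|Q_t-P_t(w)|\leq3$. Hence
\begin{equation}\label{eq.Q}
|Q_{t+1}-Q_t|\leq2D+8\leq10D .
\end{equation}
If $x(w_t)>r_t+2D$, then $x(w_{t+1})>r_{t+1}$, and so $Q_{t+1}-Q_t=\Delta_t(w)+c_t$. Any $w$ can be brought into this situation by an integer translation, which does not change $\Delta_t$. Thus (\ref{eq.Q}) shows that $|\Delta_t+c_t|\leq10D$ everywhere, and in particular $|c_t|\leq11D$.

Let $E_t=Q_{t+1}-Q_t-\chi_t(w)(\Delta_t(w)+c_t)$. The following cases cover all possibilities.
\begin{itemize}
\item If $x(w)\leq0$, then $\chi_t(w)=0$ and $Q_t=Q_{t+1}=y(w)$, so $E_t=0$.
\item If $x(w_t)>r_t+2D$, we have just seen that $E_t=0$.
\item If $x(w)>0$ and $x(w_t)<r_t-2D$, then $\chi_t(w)=0$, and $Q$ agrees with $P$ at both times $t$ and $t+1$. So $|E_t|\leq2$ by (\ref{eq.step}).
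\item If $|x(w_t)-r_t|\leq2D$, then $|E_t|\leq10D+10D$.
\end{itemize}
In each case $|E_t|\leq\theta_t(w)$. Summing over $t$ and using $|Q_n-P_n(w)|\leq3$ proves the lemma.
\end{proof}

\subsection{Following the same orbit backwards.}\label{sec.backward}

Write $r=r_n$. We repeat the construction with time reversed and with left and right exchanged. Formally, we apply $\S$\ref{sec.forward} to the map $SF^{-1}S$ and the point $S(w_n)$, where $S(x,y)=(r-x,y)$. This map commutes with the integer translations, and it has the same bound $D$ and the same function $d$ as $F$.

In the original coordinates, the outcome is as follows. Let
$$C'_t=F^{t-n}(\{x\geq r\}),\qquad l_t=\min_{C'_t}x .$$
The estimates (\ref{eq.r}) become
\begin{equation}\label{eq.l}
|l_{t+1}-l_t|\leq D,\qquad d(n-t)-1\leq r-l_t\leq d(n-t).
\end{equation}
Given $w$, let $\sigma'$ be the horizontal segment going rightwards from $w$ to the first point $q'$ of $C'_0$, and define $P'(w)=y(F^n(q'))$. Put
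\begin{align*}
\chi'_t(w)&=\one[\,x(w_{t+1})<l_{t+1}\,],\\
\theta'_t(w)&=2\cdot\one[\,x(w_n)<r,\ x(w_{t+1})\geq l_{t+1}\,]+20D\cdot\one[\,|x(w_{t+1})-l_{t+1}|\leq2D\,].
\end{align*}
The backward step from $w_{t+1}$ to $w_t$ changes $y$ by $-\Delta_t(w)$. So Lemma \ref{forward} provides numbers $c'_t\in[-11D,11D]$ such that, for every $w$,
\begin{equation}\label{eq.backward}
\Big|\,P'(w)-y(w_n)+\sum_{t=0}^{n-1}\chi'_t(w)\big(\Delta_t(w)+c'_t\big)\Big|\ \leq\ 3+\sum_{t=0}^{n-1}\theta'_t(w).
\end{equation}

The two constructions are tied together by the choice $r=r_n$. Let $\zeta$ be the rightmost point of $C_n$ used to define $\kappa_n$. Since $F^n(\{x<0\})\subset\{x<r\}$, we have $C'_0\subset\{x\geq0\}$. The point $F^{-n}(\zeta)$ belongs to $C'_0$ and to the line $\{x=0\}$. Therefore $l_0=0$, and $F^{-n}(\zeta)$ is a leftmost point of $C'_0$. The offset at this point, for the reversed construction, is $y(\zeta)-y(F^{-n}(\zeta))=-\kappa_n$.

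\begin{lemma}\label{match}
For every $w\in\R^2$ we have $|P_n(w)-P'(w)-\kappa_n|\leq3$.
\end{lemma}

\begin{proof}
If $x(w_n)\geq r$, then $P'(w)=y(w_n)$, and the claim is item 2 of Lemma \ref{jordan} for the path $\sigma_n$. If $x(w)\leq0$, then $P_n(w)=y(w)$, and the claim is the same item in the reversed construction, for the path $\sigma'$ and the offset $-\kappa_n$.

There remains the case $x(w)>0$, $x(w_n)<r$. Then $\sigma_n\cup F^n(\sigma')$ is a path from $F^n(0,P_n(w))$ to $(r,P'(w))$. It avoids $\operatorname{int}C_n$, because $\sigma'\subset\{x>0\}$. It meets $\{x\geq r\}$ only at its final point, because $\sigma_n\subset\{x<r\}$ and $\sigma'$ meets $C'_0$ only at $q'$. Item 2 of Lemma \ref{jordan} applies once more.
\end{proof}

We can now eliminate $P_n$ and $P'$ from Lemma \ref{forward}, inequality (\ref{eq.backward}) and Lemma \ref{match}. Since $y(w_n)-y(w)=\sum_t\Delta_t(w)$, we obtain the following inequality at every point of $\R^2$:
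\begin{equation}\label{eq.key}
\Big|\,\kappa_n+\sum_{t=0}^{n-1}\Big((1-\chi_t-\chi'_t)\,\Delta_t-c_t\chi_t-c'_t\chi'_t\Big)\Big|\ \leq\ 9+\sum_{t=0}^{n-1}(\theta_t+\theta'_t).
\end{equation}

\subsection{Averaging; proof of Main Lemma \ref{main}.}\label{sec.average}

We sum (\ref{eq.key}) over the horizontal translates of a point, and then integrate. Fix an integer $L$ with $2Dn+1\leq L\leq2Dn+2$. For a function $g$ on $\R^2$ and $w\in[0,1)^2$, write
$$g^*(w)=\sum_{j=-L}^{L}g\big(w+(j,0)\big).$$
Let $\eta$ be either $\mu$ or $\nu$, and let $(\alpha,\beta)$ be its rotation vector.

\medskip
\noindent\textbf{The main terms.} For $w\in[0,1)^2$ and $0\leq t\leq n$ we have $|x(w_t)|\leq Dn+1$. Also $|r_t|,|l_t|\leq Dn$, since $r_0=l_0=0$. By the choice of $L$, counting integers gives
$$\chi_t^*(w)=L-\lfloor r_t-x(w_t)\rfloor,\qquad (\chi'_t)^*(w)=L+\lceil l_{t+1}-x(w_{t+1})\rceil .$$
Hence $(1-\chi_t-\chi'_t)^*$ differs from $r_t-l_t$ by at most $2D+1\leq3D$. As $\Delta_t$ is periodic, bounded by $D$ and of mean $\beta$, it follows that
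\begin{equation}\label{eq.av1}
\Big|\int\big((1-\chi_t-\chi'_t)\Delta_t\big)^*\,d\eta-\beta\,(r_t-l_t)\Big|\leq3D^2 .
\end{equation}
Moreover $\int x(w_t)\,d\eta\in[t\alpha,t\alpha+1]$ for both measures. So the $\mu$- and $\nu$-integrals of $\chi_t^*$ differ by at most $2$, and the same holds for $(\chi'_t)^*$. Therefore
\begin{equation}\label{eq.av2}
\Big|\int(c_t\chi_t+c'_t\chi'_t)^*\,d\mu-\int(c_t\chi_t+c'_t\chi'_t)^*\,d\nu\Big|\leq44D .
\end{equation}

\noindent\textbf{The error terms.} The first indicator in $\theta_t$ is nonzero at $w+(j,0)$ exactly when $-x(w)<j\leq r_t-x(w_t)$. Since $r_t\leq d(t)$, the number of such $j$ is at most $d(t)-(x(w_t)-x(w))+1$, a positive function of $w$ whose mean is $e(t)+1$. The second indicator is nonzero for at most $4D+1$ values of $j$. The same count applies to $\theta'_t$, using (\ref{eq.l}). Thus
\begin{equation}\label{eq.av3}
\int\theta_t^*\,d\eta\leq2e(t)+102D^2,\qquad\int(\theta'_t)^*\,d\eta\leq2e(n-t-1)+102D^2 .
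\end{equation}

\noindent\textbf{Conclusion.} Let $W=\sum_{t=0}^{n-1}(r_t-l_t)$. We sum and integrate (\ref{eq.key}), and use (\ref{eq.av1}), (\ref{eq.av3}) and $9(2L+1)\leq81nD^2$. This gives
$$\Big|\,(2L+1)\kappa_n+\beta W-\sum_{t=0}^{n-1}\int(c_t\chi_t+c'_t\chi'_t)^*\,d\eta\,\Big|\ \leq\ 4n\,\bar e(n)+288\,nD^2 .$$
The numbers $\kappa_n$ and $W$ do not depend on $\eta$. Comparing the cases $\eta=\mu$ and $\eta=\nu$ and using (\ref{eq.av2}), we get
$$(b-a)\,W\leq8n\,\bar e(n)+620\,nD^2 .$$
On the other hand, (\ref{eq.r}) and (\ref{eq.l}) give
$$r_t-l_t\ \geq\ d(t)+d(n-t)-d(n)-2\ =\ e(t)+e(n-t)-e(n)-2 .$$
Since $e(n)\geq e(0)$, summing over $t$ yields $W\geq n\,(2\bar e(n)-e(n)-2)$. Finally $b-a\leq2D$, and so
$$(b-a)\big(2\bar e(n)-e(n)\big)\leq8\,\bar e(n)+624\,D^2 .$$
This proves the Main Lemma, and with it Theorems D and E. \qed

\addcontentsline{toc}{section}{References}

\begin{thebibliography}{GKT14}

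\bibitem[AZ15]{az}
S.~Addas-Zanata, \emph{Uniform bounds for diffeomorphisms of the torus and a conjecture of Boyland}, J. London Math. Soc. \textbf{91} (2015); arXiv:1403.7533.

\bibitem[D\'av13]{dav0}
P.~D\'avalos, \emph{On torus homeomorphisms whose rotation set is an interval}, Math. Z. \textbf{275} (2013); arXiv:1111.2378.

\bibitem[D\'av18]{dav}
P.~D\'avalos, \emph{On annular maps of the torus and sublinear diffusion}, J. Inst. Math. Jussieu \textbf{17} (2018); arXiv:1311.0046.

\bibitem[FM90]{fm}
J.~Franks and M.~Misiurewicz, \emph{Rotation sets of toral flows}, Proc. Amer. Math. Soc. \textbf{109} (1990), 243--249.

\bibitem[GKT14]{gkt}
N.~Guelman, A.~Koropecki and F.~A. Tal, \emph{A characterization of annularity for area-preserving toral homeomorphisms}, Math. Z. \textbf{276} (2014); arXiv:1211.5044.

\bibitem[GT25]{gt}
P.-A. Guih\'eneuf and F.~A. Tal, \emph{Bounded deviations in higher genus I: closed geodesics}, arXiv:2511.14222 (2025).

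\bibitem[Koc21]{koc}
A.~Kocsard, \emph{On the dynamics of minimal homeomorphisms of $\T^2$ which are not pseudo-rotations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021); arXiv:1611.03784.

\bibitem[KPS21]{kps}
A.~Koropecki, A.~Passeggi and M.~Sambarino, \emph{The Franks--Misiurewicz conjecture for extensions of irrational rotations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem[KT14]{kt}
A.~Koropecki and F.~A. Tal, \emph{Area-preserving irrotational diffeomorphisms of the torus with sublinear diffusion}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[LC88]{lc88}
P.~Le Calvez, \emph{Propri\'et\'es des attracteurs de Birkhoff}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 241--310.

\bibitem[LC05]{lc05}
P.~Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES \textbf{102} (2005), 1--98.

\bibitem[LCT18]{lct}
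P.~Le Calvez and F.~A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018); arXiv:1503.09127.

\bibitem[MZ89]{mz}
M.~Misiurewicz and K.~Ziemian, \emph{Rotation sets for maps of tori}, J. London Math. Soc. \textbf{40} (1989), 490--506.

\bibitem[PS20]{ps}
A.~Passeggi and M.~Sambarino, \emph{Deviations in the Franks--Misiurewicz conjecture}, Ergodic Theory Dynam. Systems \textbf{40} (2020); arXiv:1803.03294.

\bibitem[SST22]{st}
G.~Silva Salom\~ao and F.~A. Tal, \emph{Non-existence of sublinear diffusion for a class of torus homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{42} (2022); arXiv:2003.12892.

\end{thebibliography}

\end{document}
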